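# Irrationality of Moduli Spaces of Vector Bundles over Special Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a prime $p$ divide the rank and the degree. We show that the moduli space of semistable bundles with fixed determinant over a complex curve of genus $g$ is not stably rational, nor even retract rational, unless the curve lies in a countable union of subvarieties of $M_g$ of codimension greater than $(g-g_p)/3$. Here $g_p=3p+6$ for $p\ge 7$, and $g_p\le 42$ otherwise. The proof uses elementary transformations over a division algebra with commutative reduction.

**Contents.** 1. Introduction. 2. Preliminaries. 3. A rigidity statement in characteristic $p$. 4. Elementary transformations over almost commutative orders. 5. Degenerations with prescribed tails. 6. Subvarieties of $M_g$ and some remarks.

## 1. Introduction

**1.1.** Let $X$ be a smooth projective complex curve of genus $g\ge2$ and $L$ a line bundle of degree $d$ on $X$. Write $\mathcal M(n,L)$ for the moduli space of semistable bundles of rank $n$ with determinant $L$. It is unirational. Its rationality was studied by Tjurin [T], Narasimhan–Ramanan [NR] and Newstead [N], and the coprime case was settled by King and Schofield.

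**Theorem 1.2** ([KS]). *If $\gcd(n,d)=1$, then $\mathcal M(n,L)$ is rational for every curve $X$.*

**1.3.** For $n\mid d$, Hu and Li [HL] built a birational model of $\mathcal M(n,L)$ from elementary transformations of the trivial bundle. It is fibered over a linear system, with geometrically rational fibers. They observed that a twisted torus prevents one from deducing rationality.

We prove a converse to Theorem 1.2 in large genus. Degeneration arguments usually reach only the very general member of a family, and leave open what happens even on divisors. Our result holds up to a codimension that grows linearly with $g$.

Define integers $m_2\le m$ and $g_p=m+m_2$ by the following table.

| $p$ | $2$ | $3$ | $5$ | $\ge7$ |
|---|---|---|---|---|
| $m_2$ | $21$ | $10$ | $9$ | $p+3$ |
| $m$ | $21$ | $10$ | $13$ | $2p+3$ |
| $g_p$ | $42$ | $20$ | $22$ | $3p+6$ |

Let $c(X)$ be the codimension of the smallest subvariety of $M_g$ that is defined over $\overline{\mathbb Q}$ and contains $[X]$. Thus the field of moduli of $X$ has transcendence degree $3g-3-c(X)$.

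**Theorem 1.4.** *Let $p$ be a prime dividing $n$ and $d$. If*
$$g\ \ge\ g_p+3\,c(X),$$
*then $\mathcal M(n,L)$ is not retract rational. In particular it is neither rational nor stably rational.*

Recall that a variety is *retract rational* if the identity of some dense open subset factors through an open subset of an affine space. Combining the two theorems gives:

**Corollary 1.5.** *Fix $n$, $d$ and $c$, and let $g$ be sufficiently large. Let $X$ be a very general member of any irreducible subvariety of $M_g$ of codimension at most $c$. Then $\mathcal M(n,L)$ is rational if $\gcd(n,d)=1$, and is not stably rational otherwise.*

This applies, for instance, to curves with a vanishing theta-null and to Brill–Noether loci of bounded codimension. The case $c=0$ is that of a very general curve. We know of no published example of a curve for which $\mathcal M(n,L)$ is irrational.

A *tail* of a stable curve is a smooth component that meets the rest of the curve in one point. Theorem 1.4 rests on a criterion that ignores everything except some of the tails.

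**Theorem 1.6.** *For each prime $p$ there are an algebraically closed field $\tilde k$ of characteristic $0$ and smooth curves $C_1,\dots,C_m$ over $\tilde k$, the first $m_2$ of genus $2$ and the others of genus $1$, with the following property. Let $\mathcal X$ be a stable curve over $\tilde k[[s]]$ with smooth generic fiber, whose closed fiber has $C_1,\dots,C_m$ among its tails. If $p\mid\gcd(n,d)$, then the space $\mathcal M(n,L)$ of the geometric generic fiber is not retract rational.*

**1.7.** A point of the stable locus of $\mathcal M(n,L)$ over a field carries a Brauer class. We construct a point that no rational curve joins to a point with trivial class.

The class comes from a division algebra over a valued field whose reduction is a purely inseparable field extension. The condition that the determinant is fixed reduces to additive equations in this extension. A degree count shows that a sufficiently general solution cannot move in a rational family. Finally, the vanishing theorem for tautological classes [GV, FP] forces every subvariety of $M_g$ of small codimension to acquire the required tails.

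Reduction modulo $p$ as a way to exclude rational curves is due to Kollár [K1]. Specialization in the stable rationality problem goes back to Voisin [V] and Colliot-Thélène–Pirutka [CP]; see [H] for recent developments. Lemma 2.2 is a variant of the specialization of R-equivalence [K2]. Lemma 4.2 is close to computations of Kato [Ka] and Bezrukavnikov–Kaledin [BK]. The argument of §6 is modeled on Looijenga's proof of Diaz's bound [Lo].

**1.8.** We collect general facts in §2 and carry out the degree count in §3. In §4 we derive the additive equations and construct a general solution. Theorem 1.6 is proved in §5 and Theorem 1.4 in §6.

**1.9.** We use the following notation.

- $q=p^r>1$ is the largest power of $p$ dividing $\gcd(n,d)$.
- $k_0=\overline{\mathbb F}_p$, and $k$ is the completed algebraic closure of $k_0((\hbar))$.
- $\tilde k$ is an algebraic closure of $W(k)[1/p]$.
- $\mathcal O_F$ is the valuation ring of a valued field $F$, and $\mathfrak m$ is its maximal ideal. A bar denotes reduction.

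## 2. Preliminaries

**Definition 2.1.** Let $\mathcal U$ be a closed subscheme of $\mathbb A^l_F$. A subset $\Sigma\subset\mathcal U(F)$ is *saturated* if the following holds. Whenever $\omega\in\mathcal U(F(u))$ is regular with value in $\Sigma$ at one point of $\mathbb P^1(F)$, it is so at every point of $\mathbb P^1(F)$.

**Lemma 2.2.** *Let $F$ have a real valuation with residue field $\kappa$, and let $\Sigma\subset\kappa^l$. Consider valued extensions $F'/F$ with residue field $\kappa(u)$, and points of $\mathcal U(F')$ with integral coordinates. Suppose that whenever the reduction of such a point is regular at $u=0$ with value in $\Sigma$, the same holds at $u=\infty$. Then the set of integral points of $\mathcal U(F)$ reducing into $\Sigma$ is saturated.*

*Proof.* Let $\omega$ be as in Definition 2.1. We may take the two points of $\mathbb P^1(F)$ to be $0$ and $\infty$. Consider the Gauss norms $|u|=\rho$ for $0<\rho<\infty$.

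Call $\rho$ critical if it is the absolute value of a zero or pole of a nonzero coordinate of $\omega$, or if the norm of a coordinate passes through $1$ at $\rho$ with nonzero slope. There are finitely many critical radii. Between them each nonzero coordinate has a dominant monomial. So on each such interval, $\omega$ is either nowhere integral, or integral with a fixed reduction in $\kappa^l$.

On the first interval the reduction lies in $\Sigma$. Suppose this holds just below a critical radius. By continuity $\omega$ is integral at that radius. The residue field there is a rational function field over $\kappa$, whose places $0$ and $\infty$ give the reductions on the two adjacent intervals. The hypothesis therefore carries us to the next interval. The last interval gives the assertion at $\infty$. ∎

**2.3.** Let $A$ be a central simple $F$-algebra with class $\alpha$, and let $C$ be a smooth projective curve over $F$. An *$A$-line bundle* is a locally free right $A\otimes\mathcal O_C$-module $I$ of rank one. Its reduced norm $\operatorname{Nrd}I$ is a line bundle. Over $\overline F$ these are the vector bundles of rank $\deg A$ and their determinants.

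A generic trivialization makes $I$ a fractional ideal. Its *divisor* is given locally by the reduced norm of a generator, so that $\operatorname{Nrd}I=\mathcal O(-\operatorname{div}I)$.

The divisors that occur are those whose multiplicity at each closed point $x$ is divisible by $\operatorname{ind}\alpha_{F(x)}$. We call them *$\alpha$-divisors*. Their degrees are divisible by $\operatorname{ind}\alpha$. They are the images of zero-cycles on the product of $C$ with the Severi–Brauer variety of $A$. Hence they specialize to divisors of the same kind at any discrete valuation where $\alpha$ is unramified.

**Lemma 2.4.** *In characteristic $0$, two fractional ideals with the same divisor are fibers of a family over $\mathbb A^1_F$ with constant divisor.*

*Proof.* The ideals differ at finitely many closed points. At each of them the completed algebra is $M_a(\Delta((t)))$ for a division algebra $\Delta$. Up to a unit on the right, a generator has the form $E\cdot\operatorname{diag}(t^b,1,\dots,1)$. Here $E$ is a product of elementary matrices and $b$ is determined by the divisor. Multiplying the off-diagonal entries of elementary matrices by a parameter gives the family. ∎

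**2.5.** Let $K\supset k_0$ be a field. A *Poisson field* over $K$ is a field $B=K(s_1,s_2)$ of degree $q^2$, with $s_i^q\in K$, together with a nonzero $K$-linear alternating biderivation $\{\,,\}$.

Put $Z=KB^p$. Then $[B:Z]=p^2$ and $Z^{q/p}\subset K$. Let $s_1,s_2$ be any $p$-basis of $B/Z$, with partial derivatives $\partial_1,\partial_2$, and let $w=\{s_1,s_2\}$. Set
$$\tau(a)=w^p\,\partial_1^{p-1}\partial_2^{p-1}(a/w).\tag{2.1}$$
This is a surjective $Z$-linear map $B\to Z$ with kernel $w(\partial_1B+\partial_2B)$.

The map $\tau$ does not depend on the $p$-basis. Indeed, for the form $\Omega=ds_1\wedge ds_2/w$, the Cartier operator sends $a\Omega$ to $\tau(a)$ times the Frobenius twist of $\Omega$; see [Kz, 7.2].

Let $\partial$ be a derivation of $B$ that preserves $K$. Then
$$\partial\tau(a)=\tau(\partial a+f_\partial a),\qquad f_\partial=\partial_1(\partial s_1)+\partial_2(\partial s_2)-\partial w/w.\tag{2.2}$$
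To check this, write $\partial$ as the sum of $\sum(\partial s_i)\partial_i$ and a derivation killing $s_1,s_2$. The first summand kills $Z$, and the second commutes with the $\partial_i$. The first identity in (2.2) determines $f_\partial$, so $f_\partial$ is also independent of the $p$-basis.

## 3. A rigidity statement in characteristic $p$

Fix nonzero constants $c_1,c_1',c_2,c_2'\in k_0$. They will be specified in Lemma 4.3.

**Definition 3.1.** A *system* over $K$ is a Poisson field $B$ with elements $\xi_1,\dots,\xi_m$ and $\xi'_1,\dots,\xi'_{m_2}$ such that $B=K(\xi_1,\xi_2)$, $\tau(1)=0$, and
$$\begin{aligned}
&\tau(\xi_i)=\xi_i'^{\,p},\qquad \tau(\xi_i')=(c_2\xi_i^{p^2}+c_2'\xi_i)^p&&(i\le m_2),\\
&\tau(\xi_i)=(c_1\xi_i^p+c_1'\xi_i)^p&&(i>m_2).
\end{aligned}\tag{3.1}$$
Its *coordinates* are the structure constants of $B$ in the basis $\xi_1^a\xi_2^b$ $(0\le a,b<q)$, together with the coefficients of the $\xi_i$, the $\xi'_i$ and $\{\xi_1,\xi_2\}$ in this basis.

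Derivations kill the right-hand sides of (3.1). So by (2.2), for $\partial$ preserving $K$, the vector $\Phi(\partial)=(f_\partial,\partial\xi_1,\dots,\partial\xi_m)$ lies in
$$\mathcal W=\{(f,v_1,\dots,v_m)\in B^{m+1}:\ \tau(f)=0,\ \ \tau(v_i+f\xi_i)=0\}.$$
The system is *versal* if the $K$-linear map $\Phi$ is onto $\mathcal W$.

**Theorem 3.2.** *Let $\kappa$ be finitely generated over $k_0$. Suppose that the coordinates of a system over $K=\kappa(u)$ are regular at $u=0$, and that their values there define a versal system over $\kappa$. Then the coordinates are constant.*

*Proof.* The system over $K$ is versal too. Indeed, the differentials of $u,\xi_1^q,\xi_2^q$ are independent at $u=0$. Hence every derivation of the special fiber that preserves $\kappa$ lifts to a derivation of $B$ that preserves $K$ and kills $u$. The generic rank of $\Phi$ is therefore at least its rank at $0$, and $\dim\mathcal W$ is constant.

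Let $Y\to Y_1\to\mathbb P=\mathbb P^1_\kappa$ be the regular projective curves with function fields $B\supset Z\supset K$. Write $\phi$ for either projection to $\mathbb P$. All degrees are taken over $\kappa$. Put
$$\delta=-\deg\phi_*\mathcal O_Y,\qquad\delta_1=-\deg\phi_*\mathcal O_{Y_1}.$$
Since $H^0(\phi^*\mathcal O(-1))=0$, every subsheaf of $\phi_*\mathcal O_Y$ has degree at most $0$. In particular $\delta,\delta_1\ge0$.

*Step 1: the sheaf of derivations.* Let $T_Y$ and $T_{\mathbb P}=\mathcal O^N\oplus\mathcal O(2)$ be the sheaves of derivations over $k_0$. Let $T\subset T_Y$ be the rank two bundle of $K$-linear derivations. Let $\mathcal D\subset T_{\mathbb P}$ be the corank two subbundle killing $\xi_1^q$ and $\xi_2^q$, and write $\deg\mathcal D=2-\nu$ with $\nu\ge0$.

The sheaf $T_Y/T$ has finite colength $\varepsilon$ in $\phi^*\mathcal D$. By duality $\deg\omega_{Y/\mathbb P}=2\delta$, so $\deg T_Y=2q^2-2\delta$. Therefore
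$$\deg T=q^2\nu+\varepsilon-2\delta.\tag{3.2}$$

Locally $\mathcal O_Y$ has a $p$-basis over $\mathcal O_{Y_1}$, and $\partial_1^{p-1}\partial_2^{p-1}$ generates the dual of $\mathcal O_Y$. Its transformation rule gives $\omega_{Y/Y_1}\cong(\det T)^{p-1}$. Thus $(p-1)\deg T=2\delta-2p^2\delta_1$. Since $\deg T\ge-2\delta$ by (3.2), we get
$$\deg T\le2\delta,\qquad\delta_1\le\delta/p.\tag{3.3}$$

The derivations of $\mathcal O_Y$ that preserve $K$ form a sheaf $\mathcal E$ on $\mathbb P$. It is an extension by $\phi_*T$ of a subsheaf of $\mathcal D$ of colength at most $\varepsilon$. So
$$\deg\mathcal E\ge(\deg T-2\delta)+(2-\nu-\varepsilon)\ge2-4\delta.$$

The bracket is a rational section of $\det T$. Let $j=j_v$ be its pole order at a closed point $v\in Y$, negative at a zero. Let $\mathcal E'\subset\mathcal E$ consist of the derivations that preserve $\mathfrak m_v$ whenever $j_v\ne0$. Its colength is at most
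$$\sum_{j_v\neq0}\deg v\ \le\ \deg T+\sum_{j_v>0}(1+j_v)\deg v.$$

The map $\Phi$ is injective on $\phi_*T$. Its kernel therefore embeds in $T_{\mathbb P}$ and has degree at most $2$. We conclude that
$$\deg\Phi(\mathcal E')\ \ge\ -6\delta-\sum_{j_v>0}(1+j_v)\deg v.\tag{3.4}$$

*Step 2: an upper bound.* Let $e\in\{1,p\}$ be the ramification index of $v$ over $Y_1$. By (2.1), the smallest value of $v$ on $\tau(\mathfrak m_v^a)$ is
$$b_v(a)=e\left\lfloor\frac{a-(p-1)j}{e}\right\rfloor,\qquad a-(p-1)(j+1)\le b_v(a)\le a-(p-1)j.\tag{3.5}$$
We shall choose integers $a_{iv}$, almost all zero, such that $v(\partial\xi_i)\ge a_{iv}$ for local sections $\partial$ of $\mathcal E'$. Put
$$G_{iv}=a_{iv}-b_v(a_{iv})/p^2.$$
The kernel of $\tau$ on $\phi_*\mathcal O_Y(-\sum_v a_{iv}v)$ has degree $-(\delta-\delta_1)-\sum_vG_{iv}\deg v$.

By (2.2), $f_\partial$ is regular for $\partial\in\mathcal E'$. So the first projection of $\Phi(\mathcal E')$ has image of degree at most $0$. By versality, the kernel of that projection has full rank in the sum of the $m$ kernels just described. Together with (3.3) and (3.4) this gives
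$$\Bigl(m\frac{p-1}{p}-6\Bigr)\delta+\sum_{i,v}G_{iv}\deg v\ \le\ \sum_{j_v>0}(1+j_v)\deg v.\tag{3.6}$$

*Step 3: the local terms.* Let $\mu,\mu'\ge0$ be the pole orders of $\xi_i,\xi_i'$ at $v$, and put $J=(p-1)\max(j+1,0)$. From (3.1) and (3.5),
$$p^2\mu\le\mu+J\quad(i>m_2),\qquad p\mu'\le\mu+J,\quad p^3\mu\le\mu'+J\quad(i\le m_2).$$
Thus $\mu>0$ forces $j\ge p$ in the first case and $j\ge p^2\mu$ in the second. If $j\le0$, then $\mu=\mu'=0$.

Suppose $j\ge0$, and take $a_{iv}=-\mu$.

- If $\mu=0$, then $G_{iv}\ge(p-1)j/p^2$.
- If $\mu>0$ and $i>m_2$, then $b_v(-\mu)\le v(\tau\xi_i)=-p^2\mu$, so $G_{iv}\ge0$.
- If $i\le m_2$, then in all cases
$$G_{iv}\ge\frac{(p-1)j-(p^2-1)\mu}{p^2}\ge\frac{(p-1)(p^2-p-1)}{p^4}\,j.$$

The numbers in 1.3 satisfy
$$m(p-1)>\max(2p^2,6p),\qquad m_2(p-1)>p(p+1),$$
$$m_2(p-1)(p^2-p-1)>p^2(p^2+1).$$
Use these in the ranges $1\le j<p$, $\ p\le j<p^2$ and $j\ge p^2$ respectively. They give $\sum_iG_{iv}>1+j$ whenever $j>0$.

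Suppose $j<0$. If $b_v(0)=0$, take $a_{iv}=0$, so that $G_{iv}=0$. Otherwise $\tau(\mathcal O_v)\subset\mathfrak m_v$. Then the residue of $\xi_i$ is a root, in $k_0$, of the additive polynomial in (3.1), and the residue of $\xi'_i$ is zero. Subtracting this root from $\xi_i$ changes neither (3.1) nor $\partial\xi_i$.

After doing so, let $a_{iv}$ be $v(\xi_i)$ if $i>m_2$, and $\min(v(\xi_i),v(\xi_i'))$ if $i\le m_2$. One of the right-hand sides of (3.1) has valuation exactly $pa_{iv}$. Hence $b_v(a_{iv})\le pa_{iv}$ and $G_{iv}\ge0$.

*Step 4.* Now (3.6) shows that the bracket has no poles. By Step 3, all $\xi_i$ and $\xi_i'$ are regular on $Y$, hence algebraic over $\kappa$. So $Y$ is the projective line over $\kappa(\xi_1,\xi_2)$. The function $\{\xi_1,\xi_2\}$ is then regular, hence constant as well. ∎

## 4. Elementary transformations over almost commutative orders

**Definition 4.1.** Let $F$ be a complete valued extension of $k$ with residue field $K$. An *almost commutative order* is an $\mathcal O_F$-algebra $\Lambda$, free of rank $q^2$, with a form $\operatorname{Nrd}$ of degree $q$, such that:

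1. the structure constants and the coefficients of $\operatorname{Nrd}$ lie in the Zariski closure, over $\mathbb Z$, of those of central simple algebras with their reduced norms;
2. $[\Lambda,\Lambda]\subset\hbar\Lambda$;
3. $B=\Lambda/\mathfrak m\Lambda$ is a Poisson field over $K$ for the bracket induced by $[a,b]/\hbar$.

We do not require $\Lambda\otimes F$ to be central. By (1), however, the polynomial identities satisfied by reduced norms hold in $\Lambda$. In particular $\operatorname{Nrd}(a)^q$ is the determinant of multiplication by $a$, so $\operatorname{Nrd}$ reduces to $\bar a\mapsto\bar a^q$.

**Lemma 4.2.** *We have $\tau(1)=0$. If $a\in\Lambda$ and $\bar a\notin Z$, then $a^q-\operatorname{Nrd}a\in\hbar\Lambda$ and*
$$\operatorname{Nrd}(1-\hbar a)\equiv1+\hbar^q\bigl(\tau(\bar a)-\bar a^p\bigr)^{q/p}\pmod{\hbar^q\mathfrak m}.$$

*Proof.* Complete $\bar a$ to a $p$-basis $(\bar a,b)$ of $B/Z$, and let $w=\{\bar a,b\}$. Then $\bar a$ has degree $q$ over $K$. Let $P(T)=\operatorname{Nrd}(T-a)=\sum d_iT^i$.

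The algebra $\Lambda$ is a free right module of rank $q$ over $\mathcal O_F[a]$, and left multiplication by $a$ has characteristic polynomial $P$ on this module. This holds for matrix algebras, hence for $\Lambda$ by (1). So $[a,\cdot\,]/\hbar$ has characteristic polynomial $\hbar^{-q}P(a+\hbar T)$.

This operator reduces to $H=w\partial_b$. Deligne's identity [Kz, 5.3] gives $H^p=\lambda H$ with
$$\lambda=-\partial_b^{p-1}(w^{p-1})\in Z(\bar a).$$
The characteristic polynomial of $H$ over $Z(\bar a)$ is $T^p-\lambda T$. Taking the norm to $K(\bar a)$, we find
$$\hbar^{-q}P(a+\hbar T)\equiv T^q-\lambda^{q/p}T^{q/p}\pmod{\mathfrak m}.\tag{4.1}$$

Let $0<i<q$, and let $l$ be the largest power of $p$ dividing $i$. Then $\binom il$ is a unit. The coefficient of $T^l$ in (4.1) shows that $|d_i|\le|\hbar|^{q-l}$, with strict inequality if $l<q/p$. In particular $a^q-\operatorname{Nrd}a\in\hbar\Lambda$.

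Let $e_i$ be the residue of $d_{iq/p}/\hbar^{q-q/p}$. The coefficient of $T^{q/p}$ gives
$$-\lambda^{q/p}=\sum_{i=1}^{p-1}i\,e_i\,\bar a^{(i-1)q/p}.$$
By (2.1), the coefficients of $\bar a^{p-1}$ and $\bar a^{p-2}$ in $\lambda$ over $Z$ are $\tau(1)$ and $\tau(\bar a)$. Hence $\tau(1)=0$ and $e_{p-1}=\tau(\bar a)^{q/p}$.

Finally, in $\operatorname{Nrd}(1-\hbar a)=\sum d_i\hbar^{q-i}$ only the terms $i=q,\ q-q/p,\ 0$ survive modulo $\hbar^q\mathfrak m$, and $\bar d_0=-\bar a^q$. ∎

We now choose the tails.

**Lemma 4.3.** *For $\gamma=1,2$ there are a smooth curve $C$ of genus $\gamma$ over $\mathcal O_k$, coordinates $x_1,\dots,x_\gamma$ on the formal group $G$ of its Jacobian, and $\epsilon_i\in k$ with $|\hbar|<|\epsilon_i|<1$, such that the following holds in the coordinates $y_i=x_i/\epsilon_i$. The group law is integral and reduces to addition. Moreover $[p]^*y_i=\hbar^{p-1}\Psi_i^p$ with $\Psi_i\in\mathcal O_k\langle y\rangle$, where*
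$$\bar\Psi=c_1y_1^p+c_1'y_1\quad(\gamma=1),\qquad\bar\Psi=(y_2,\ c_2y_1^{p^2}+c_2'y_1)\quad(\gamma=2)$$
*for nonzero constants $c_\gamma,c_\gamma'\in k_0$.*

*Proof.* We take a curve over $k_0$ with $a$-number $1$ and deform it over $k_0[[s]]$ so that the Hasse invariant vanishes to first order. This is possible because the non-ordinary divisor is smooth at points of $a$-number $1$ [NO], and the Torelli map is étale in genus at most $2$. Put $\eta=s^{1/p}$ and write $[p]^*x_i=\psi_i^p$, with $\psi_i$ defined over $k_0[[\eta]]$.

For $\gamma=1$ we have $\psi=(c_1x^p+\cdots)+\eta(c_1'x+\cdots)$. Take $\epsilon_1^{p+1}=\hbar$ and $\eta=\epsilon_1^{p-1}$.

For $\gamma=2$, take a principally polarized supersingular surface $J$ with $a$-number $1$ [MB]. It is not a product, so it is the Jacobian of a smooth curve. The quotient $J/\alpha_p$ is superspecial [O]. Its complete local ring $R'=k_0[[x_1^p,x_2]]\subset k_0[[x_1,x_2]]$ therefore satisfies $[p]^*R'=R'^{\,p^2}$.

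It follows that $[p]^*x_1$ is the $p$-th power of an element of $R'$. This element has a nonzero linear term, because the Hasse–Witt matrix of $J$ is not zero. So we may take it as $x_2$. Then $[p]^*x_2=\varphi^{p^2}$, where $x_2$ and $\varphi$ generate $R'$. Thus, modulo $\eta$,
$$\psi_1=x_2,\qquad\psi_2\equiv c_2x_1^{p^2}\pmod{(x_1^{2p^2},x_2^p)},\qquad c_2\ne0.$$
Since $[p]$ is a homomorphism, $x_2(a+b)$ equals $x_2(a)+x_2(b)$ plus terms of degree at least two in $\psi(a),\psi(b)$, again modulo $\eta$.

In the deformation, the condition on the Hasse invariant says that the coefficient of $x_1$ in $\psi_2$ is $c_2'\eta+O(\eta^2)$ with $c_2'\ne0$. Take
$$\epsilon_1^{p^2+1}=\hbar,\qquad\epsilon_2=\epsilon_1^{p^2-p+1},\qquad\eta=\epsilon_1^{p^2-1}.$$
Then $\epsilon_2^p=\hbar^{p-1}\epsilon_1$ and $\epsilon_1^{p^3}=\hbar^{p-1}\epsilon_2$. The assertions follow by substitution. ∎

**4.4.** The generic fiber $G_k$ is ordinary, so it is isomorphic to $\widehat{\mathbb G}_m^\gamma$. Let $\chi=1-\hbar\ell(y)$ run through a basis of its characters, and write $\ell=\sum\ell_i$ in homogeneous parts. The identity $[p]^*\chi=\chi^p$ reads
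$$\ell^p=\sum_{i\ge1}\hbar^{(p-1)(i-1)}\,\ell_i(\Psi^p).$$
Induction on the degree shows that $\ell$ is integral. The identity then shows that $\ell\in\mathcal O_k\langle y\rangle$ and
$$\bar\ell^{\,p}=\bar\ell_1(\bar\Psi^p).\tag{4.2}$$
In particular $\bar\ell$ is an additive polynomial.

The equation for $\ell_1$ defines a finite étale group of order $p^\gamma$ over $\mathcal O_k$, because $\bar\Psi$ has invertible linear part. Hence the $\gamma$ linear forms $\bar\ell_1$ are independent over $k_0$.

**4.5.** Choose a section $P$ of $C$ with $h^0(\gamma P)=1$ on the closed fiber. Choose a finite map $t:C\to\mathbb P^1$, given by a non-special line bundle, that is a local parameter along $P$. For $z=(z_1,\dots,z_\gamma)$ put
$$\zeta=t^\gamma-z_1t^{\gamma-1}-\dots-z_\gamma.$$
For $z\in(\mathfrak m\Lambda)^\gamma$, let $D(z)$ be the divisor $\operatorname{Nrd}\zeta=0$ in the residue disc of $P$. Near $P$, the element $\zeta$ generates an elementary transformation of the trivial bundle with divisor $D(z)$, as in [HL].

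We change variables in order to compute its determinant. Put $\mathcal K=\mathcal O_k((t))$, $\mathcal K_+=\mathcal O_k[[t]]$ and $\mathcal K_-=\Gamma(C-P,\mathcal O)$. Then $\mathcal K/(\mathcal K_-+\mathcal K_+)$ is free on $t^{-1},\dots,t^{-\gamma}$. Represent the $i$-th coordinate axis of $G$ by a cocycle $g_i(x_i)\in1+x_i\mathcal K[[x_i]]$.

Now treat the $x_i$ as noncommuting variables. Successive approximation gives a factorization
$$g_1(x_1)\cdots g_\gamma(x_\gamma)=g_-\cdot t^{-\gamma}\zeta\cdot g_+,\tag{4.3}$$
where $g_\pm$ has constant term $1$ and coefficients in $\mathcal K_\pm$, and $z_i\in\mathcal O_k\langle\langle x\rangle\rangle$. The substitution $z=z(x)$ has invertible linear part, so it has an inverse $x=x(z)$.

**Lemma 4.6.** *Let $z\in(\mathfrak m\Lambda)^\gamma$, and suppose that $y_i=x_i(z)/\epsilon_i$ lies in $\Lambda$ for all $i$. For $\chi$ as in 4.4 put $f_\chi=\prod_i\chi(0,\dots,y_i,\dots,0)\in\Lambda$.*

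1. *$D(z)\sim q\gamma P$ if and only if $\operatorname{Nrd}f_\chi=1$ for all $\chi$.*
2. *If this holds and no $\bar\ell(\bar y)$ lies in $Z$, then $\tau(\bar y_i)=\bar\Psi_i(\bar y)^p$ for all $i$.*

*Proof.* Take reduced norms in (4.3). Up to sign, the class of $D(z)-q\gamma P$ is the sum $\theta$ in $G$ of the points $(0,\dots,\lambda,\dots,0)$, where $\lambda$ runs through the $q$ eigenvalues of each $y_i$. Thus $\chi(\theta)=\operatorname{Nrd}f_\chi$.

The eigenvalues of $y_i$ all have the same residue, so $\theta$ lies in the open unit polydisc. The characters $\chi$ separate the points of this polydisc, since their linear parts $\bar\ell_1$ are independent. This proves (1).

We have $f_\chi=1-\hbar a$ with $\bar a=\bar\ell(\bar y)$. Lemma 4.2 gives $\tau(\bar a)=\bar a^p$. As $\tau$ kills $p$-th powers, (4.2) turns this into $\bar\ell_1(\tau\bar y)=\bar\ell_1(\bar\Psi(\bar y)^p)$. Varying $\chi$ gives (2). ∎

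Take $m_2$ copies of the curve of genus $2$ and $m-m_2$ copies of the curve of genus $1$, and call them $C_1,\dots,C_m$. On $C_i$ we write $\xi_i$ for $y_1$ and $\xi'_i$ for $y_2$. The equations of Lemma 4.6(2) are then those of (3.1).

**Proposition 4.7.** *There are a complete field $F\supset k$, with residue field $\kappa$ finitely generated over $k_0$, an almost commutative order $\Lambda$ in a central division $F$-algebra, and elements $z$ for each $C_i$, which satisfy the hypotheses of Lemma 4.6(2) and reduce to a versal system.*

*Proof.* Choose an automorphism $s\mapsto s+s^2+\cdots$ of $k_0[[s]]$ of order $q$. It comes from a totally ramified cyclic Artin–Schreier–Witt extension with first break $1$. Putting $s=\hbar v_1$ gives an automorphism $\sigma$ of $\mathcal O_k\langle v_1\rangle$ with $\sigma v_1=v_1+\hbar v_1^2+\cdots$. This ring is free of rank $q$ over $\mathcal O_k\langle a\rangle$, where $a=\prod_i\sigma^iv_1$ reduces to $v_1^q$.

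Over the completion of $k(a,b)$ for the Gauss norm, form the cyclic algebra with $v_2^q=b$ and $v_2v_1=\sigma(v_1)v_2$. The monomials in $v_1,v_2$ span an almost commutative order, with reduction $B_0=k_0(v_1,v_2)$.

For every tail and every $\chi$, take two elements $e,e'$ of this order with indeterminate coefficients. Extend the Gauss norm to these indeterminates and complete. Put
$$f_\chi=(ev_1e^{-1}v_1^{-1})(e'v_2e'^{-1}v_2^{-1})=1-\hbar a_\chi.$$
Then $\operatorname{Nrd}f_\chi=1$, and
$$-\bar a_\chi=\frac{\{\bar e,v_1\}}{\bar ev_1}+\frac{\{\bar e',v_2\}}{\bar e'v_2}.$$
We solve $\prod_i\chi(0,\dots,y_i,\dots,0)=f_\chi$ for $y\in\Lambda^\gamma$. The reduced equations $\bar\ell(\bar y)=\bar a_\chi$ are additive and étale in the coefficients of $\bar y$. By Hensel's lemma there is a solution over a finite unramified extension $F$. Put $z=z(\epsilon y)$.

Let $\partial$ range over the derivations that preserve $\kappa$ and kill $B_0$. They have $f_\partial=0$. Also
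$$-\partial\bar a_\chi=\{\partial\bar e/\bar e,v_1\}/v_1+\{\partial\bar e'/\bar e',v_2\}/v_2.$$
By the description of $\ker\tau$ in 2.5, these elements take arbitrary independent values in $\ker\tau$. Since $\partial\bar a_\chi=\bar\ell_1(\partial\bar y)$, so do the $\partial\bar y_i$.

The space $\ker\tau$ has dimension $p^2-1>p$ over $Z$. It follows that no $\bar a_\chi$ and no $\bar\xi_i$ lies in $Z$. It also follows that $\{\bar\xi_1,\bar\xi_2\}\ne0$, since otherwise differentiation would give $\ker\tau\subset Z(\bar\xi_2)$. So $\bar\xi_1,\bar\xi_2$ generate $B$, and Lemma 4.6 yields a system.

For a $\kappa$-linear derivation $\partial=\sum\theta_i\partial_i$ we have $f_\partial=w\sum\partial_i(\theta_i/w)$. These elements fill $\ker\tau$. Hence the system is versal. ∎

## 5. Degenerations with prescribed tails

**5.1.** Lift the triples $(C_i,P,t)$ to $W(\mathcal O_k)$. Their base changes to $\tilde k$ are the curves of Theorem 1.6. They do not depend on $q$.

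Let $F$ and $\kappa$ be as in Proposition 4.7. Let $\mathcal R\supset W(k)$ be a Cohen ring of $F$, and put $\tilde F=\mathcal R\otimes_{W(k)}\tilde k$. This is a valued field with residue field $F$. Let $\tilde{\mathcal O}\subset\tilde F$ be the ring of the composite valuation, whose residue field is $\kappa$.

Let $\mathcal A$ be an Azumaya algebra of degree $q$ over a local ring, and let $z\in\mathcal A^\gamma$. Suppose that $D\in|q\gamma P|$ is mapped isomorphically by $t$ onto $\{\operatorname{Nrd}\zeta=0\}$. Then $\mathcal A[t]/\zeta\mathcal A[t]$ is an $\mathcal O_D$-module. We obtain an elementary transformation
$$0\longrightarrow I(z,D)\longrightarrow\mathcal A\otimes\mathcal O_C\longrightarrow\mathcal A[t]/\zeta\mathcal A[t]\longrightarrow0\tag{5.1}$$
with divisor $D$.

**Lemma 5.2.** *Over a discrete valuation ring, let $\mathcal I$ be an $\mathcal A$-line bundle with reduced norm $\mathcal O(-q\gamma P)$. Suppose that its closed fiber is $I_0=I(z_0,D_0)$ and that $H^1(I_0^\vee)=0$. Then $\mathcal I\cong I(z,D)$ for a lift $(z,D)$ of $(z_0,D_0)$.*

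*Proof.* By the vanishing, the inclusion of $I_0$ in (5.1) lifts to $\mathcal I$. The cokernel is finite and flat, and it is free over $\mathcal A$ on $1,\dots,t^{\gamma-1}$ by Nakayama's lemma. Expressing $t^\gamma$ in this basis gives $z$. Take $D=\operatorname{div}\mathcal I$. ∎

**5.3.** Fix $\epsilon_0\in k$ with $|\epsilon_0|<1$ and $|\epsilon_0|$ larger than all the $|\epsilon_i|$. Truncate the series $x_i(z)/\epsilon_i$ far enough that their values modulo $\hbar\Lambda$ are unchanged for $z\in(\epsilon_0\Lambda)^\gamma$. From now on $\xi_i,\xi_i'$ denote these noncommutative polynomials. Lift their coefficients, as well as $\hbar$ and $\epsilon_0$, to $W(k)$.

Consider the reduced scheme over $W(k)[1/p]$ that parametrizes the following data:

- a central simple algebra of degree $q$, with elements $z$ for each tail, such that the $\xi_1^a\xi_2^b$ $(0\le a,b<q)$ form a basis;
- for each tail, a divisor $D$ in a fixed affine chart of $|q\gamma P|$ over $W(\mathcal O_k)$, centered at $q\gamma P$, such that $t_*D=\{\operatorname{Nrd}\zeta=0\}$.

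Embed it in an affine space by the structure constants, the coefficients of $\operatorname{Nrd}$, the coordinates of the divisors, and the coefficients of
$$z/\epsilon_0,\qquad\xi_i,\qquad\xi_i',\qquad[\xi_1,\xi_2]/\hbar,\qquad(\xi_j^q+\operatorname{Nrd}(-\xi_j))/\epsilon_0\quad(j=1,2).$$
Let $\mathcal U$ be its closure over $W(k)$.

The data of Proposition 4.7 define a point of $\mathcal U(F)$ that lifts to $\mathcal U(\mathcal R)$. Indeed, the algebra lifts to $\mathcal R$. The bundles (5.1) lift with fixed reduced norm, because $\mathrm{SL}_1$ is smooth and coherent $H^2$ vanishes on a curve. Their duals have no $H^1$, since the bundles reduce to $B\otimes\mathcal O(-\gamma P)$ over $\kappa$. So Lemma 5.2 applies.

By Lemma 4.2 the coordinates of this point lie in $\mathcal O_F$. Let $\omega_0$ be their reduction to $\kappa$.

**Proposition 5.4.** *The set $\Sigma$ of points of $\mathcal U(\tilde F)$ with coordinates in $\tilde{\mathcal O}$ reducing to $\omega_0$ is nonempty and saturated.*

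*Proof.* We have just seen that it is nonempty. By Lemma 2.2 for $\tilde F$, it suffices to show that the integral points of $\mathcal U(F)$ reducing to $\omega_0$ form a saturated set. For this we apply Lemma 2.2 again.

Take an integral point of $\mathcal U(F')$, where $F'$ has residue field $\kappa(u)$, whose reduction is regular at $u=0$ with value $\omega_0$. We may assume that $F'$ is complete. We show that the reduction is constant.

The point defines an order $\Lambda$ with $[\Lambda,\Lambda]\subset\hbar\Lambda$. Its reduction is a field, because it specializes to a field at $u=0$. The last coordinates in 5.3 show that $\bar\xi_1^q,\bar\xi_2^q\in\kappa(u)$. So $\Lambda$ is almost commutative.

Since $\bar z=0$, each $\bar D$ is supported in the finite set $t^{-1}(0)$. It is therefore constant, equal to $q\gamma P$, and so $D=D(z)$. The conditions $\bar\ell(\bar y)\notin Z$ hold because they hold at $u=0$.

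By Lemmas 4.2 and 4.6 we obtain a system over $\kappa(u)$. By Theorem 3.2 its coordinates are constant. They determine the reduction of $\operatorname{Nrd}$. The remaining coordinates reduce to zero, by the choice of $\epsilon_0$ and Lemma 4.2. ∎

**5.5.** For a point of $\Sigma$, the algebra $A$ has an order over $\tilde{\mathcal O}$ whose reduction is a field. So $A$ is a division algebra. Semisimple algebras are rigid in characteristic $0$, so $A$ is central of degree $q$.

The divisors $D$ reduce to $q\gamma P$, so $t$ embeds them and (5.1) defines $A$-line bundles $I_1,\dots,I_m$. As before, $H^1(I_i^\vee)=0$ by semicontinuity. Call a tuple $(A,I_1,\dots,I_m)$ over $\tilde F$ *good* if it is isomorphic to one obtained in this way.

Consider a tuple over $\tilde F(u)$ with $\deg A=q$ and $\operatorname{Nrd}I_i\cong\mathcal O(-q\gamma P)$. Suppose that it extends over one rational point with a good fiber. By Lemma 5.2 and Proposition 5.4, it extends over every rational point with a good fiber.

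Any other extension has an isomorphic fiber. Indeed, an Azumaya order whose fiber is a division algebra is the unique maximal order. A generic isomorphism of line bundles over it can be scaled to be regular and nonzero on the fiber. There it is injective, and it is bijective because the degrees agree.

Now let $\alpha\in\operatorname{Br}\tilde F$, and let $\Delta_i$ be a principal $\alpha$-divisor on $C_i$ for each $i$. Call $(\alpha,\Delta)$ *good* if $\alpha=[A]$ and $\Delta_i+q\gamma P$ is the divisor of a fractional ideal $I_i$, for some good tuple $(A,I_1,\dots,I_m)$. By Lemma 2.4 and the preceding paragraphs, every choice of fractional ideals with these divisors is then good. We have proved:

**Corollary 5.6.** *Good pairs exist, and they have $\operatorname{ind}\alpha=q$. Let $\alpha\in\operatorname{Br}\tilde F(u)$ have index dividing $q$, and let $\Delta_i$ be principal $\alpha$-divisors over $\tilde F(u)$. If $\alpha$ is unramified and $(\alpha,\Delta)$ has a good specialization at one rational point, then the same holds at every rational point.*

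**5.7.** *Proof of Theorem 1.6.* Choose a section $x_0$ of $\mathcal X$ through a smooth point outside $C_1,\dots,C_m$. We may take $L=\mathcal O(dx_0)$.

Suppose that $\mathcal M(n,L)$ is geometrically retract rational. After extracting a root of $s$, there is a dense open subset $U$ of the stable locus over $\tilde k((s))$ that is a retract of an open subset of affine space and has a rational point $e_1$. The Brauer class of $e_1$ is zero, since $\operatorname{Br}\tilde k((s))=0$. Put $R=\tilde F[[s]]$ and $K=\tilde F((s))$.

*Step 1: a second point.* Take a good pair $([A],\Delta)$. Changing the generic trivializations, we may assume that the $\Delta_i$ avoid the nodes. Then $\sum\Delta_i$ is principal on the closed fiber of $\mathcal X_R$. Let $A'=M_{n/q}(A)$. Since $q\mid d$, the divisor $\sum\Delta_i-dx_0$ comes from a fractional $A'$-ideal on that fiber.

The stack of $A'$-line bundles on $\mathcal X_R$ with reduced norm $L$ is smooth over $R$. Its geometric generic fiber is the irreducible stack of bundles of rank $n$ and determinant $L$. Our point lifts to a smooth chart [LM, 6.3], and its lifts to $R$ are Zariski dense in a component of that chart. So it has a lift whose generic fiber is a point $e_0\in U(K)$. We lift the trivialization at the generic points of the tails as well.

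Join the images of $e_0$ and $e_1$ by a line in affine space and retract to $U$. The resulting rational curve carries an algebra of degree $n$ and a line bundle over it, both regular at $u=0$ and $u=1$. Extend the chosen generic trivialization from $u=0$. The divisor of this line bundle is then $\operatorname{div}h-dx_0$ for a function $h$ on $\mathcal X_{K(u)}$.

Let $\alpha$ be the $p$-primary part of the class of the algebra. Its index divides $n$ and $d$, hence $q$. So $\operatorname{div}h$ is an $\alpha$-divisor. Moreover $\alpha(0)=[A]$ and $\alpha(1)=0$.

*Step 2: a model of the line.* Blow up closed points of $\mathbb P^1_R$ to obtain a regular scheme $\mathcal S$ such that:

- the closed fiber, the sections $0$ and $1$, and the ramification divisor of $\alpha$ form a simple normal crossing divisor;
- the zeros and the poles of $h$ extend to subschemes of $\mathcal X\times\mathcal S$ that are finite and flat over $\mathcal S$.

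For the second condition, resolve the two rational maps to the Hilbert scheme. It implies that, for a closed point $o\in\mathcal S$, the function $h$ is a unit times a function on $\mathcal S$ at the generic point of $C_i\times o$. So $h$ defines principal divisors on the $C_i$ over $o$ and over each vertical component through $o$, and these are compatible with specialization.

Where $\alpha$ is unramified, these are divisors for the specialized class. Away from the node this follows from 2.3. At the node it follows because the node is a rational point and the total degree is zero.

There is a chain $S_0,S_1,\dots,S_{l+1}$ in $\mathcal S$, where $S_0$ and $S_{l+1}$ are the two sections and the others are projective lines over $\tilde F$. The points $o_j=S_j\cap S_{j+1}$ are rational.

*Step 3: moving along the chain.* We claim that $\alpha$ is unramified at every $o_j$, and that the pair defined there by $\alpha$ and $h$ is good.

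Suppose that $\alpha$ is unramified along $S_j$, and that its restriction to $S_j$ is unramified at $o_j$ with a good specialization $(\alpha_0,\Delta)$. This holds for $j=0$ by construction. Write $\widehat{\mathcal O}_{o_j}=\tilde F[[x,y]]$, with $S_j=\{x=0\}$ and $S_{j+1}=\{y=0\}$. Then $\alpha$ lies in
$$\operatorname{Br}\tilde F[[x,y]][1/y]=\operatorname{Br}\tilde F\oplus H^1(\tilde F,\mathbb Q/\mathbb Z).$$
Restricting to $x=0$ shows that it equals $\alpha_0$ in this group.

Over the completion of $K(u)$ along $S_{j+1}$, write $\alpha=\beta+(\psi,y)$. Here $\beta$ is a Brauer class and $\psi$ is a character over the function field of $S_{j+1}$. Let $E$ be the cyclic extension defined by $\psi$. We have just seen that $E$ embeds in $\tilde F((x))$, and that $\beta$ becomes $\alpha_0$ there. The index formula over a complete discretely valued field gives
$$q\ \ge\ \operatorname{ord}(\psi)\cdot\operatorname{ind}\beta_E\ \ge\ \operatorname{ord}(\psi)\cdot q.$$
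So $\psi=0$, and by purity $\alpha$ is unramified at $o_j$. If $j<l$, Corollary 5.6 on $S_{j+1}$ gives the hypothesis for $j+1$. This proves the claim.

In particular $\alpha$ has index $q>1$ at $o_l$. But $\alpha$ vanishes on the section $S_{l+1}$, which passes through $o_l$. This contradiction proves the theorem. ∎

## 6. Subvarieties of $M_g$ and some remarks

**6.1.** We use the vanishing theorem of Graber and Vakil [GV] in the form proved by Faber and Pandharipande [FP, Proposition 2]. On $\overline M_{g,n}$, a monomial in $\psi$ and $\kappa$ classes of degree at least $\max(g,1)$ is a sum of push-forwards of tautological classes from the boundary.

By induction, every tautological class is a rational combination of decorated strata in which the decoration at a vertex of genus $g_v$ has degree at most $\max(g_v-1,0)$.

**Proposition 6.2.** *Let $V\subset\overline M_{g,\tilde k}$ be a closed subvariety of codimension $c$, with $g\ge g_p+3c$. Then $V$ contains a curve with tails $C_1,\dots,C_m$.*

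*Proof.* The class $\kappa_1$ is ample, so $V\cdot\kappa_1^{\dim V}>0$. Hence $V$ has nonzero intersection number with a decorated stratum of dimension $c$ as in 6.1.

Let $n_v$ be the valence of a vertex $v$, and let $d_v$ be its contribution to the dimension, so that $\sum d_v=c$. Then $d_v=n_v-3$ if $g_v=0$, and $d_v\ge2g_v-2+n_v$ otherwise. Call $v$ *special* unless $(g_v,n_v)=(0,3)$. Every special vertex satisfies
$$g_v-1+n_v\le3d_v.$$

Delete the special vertices and cut the edges that meet them. What remains is a union of connected trivalent graphs, of genera $h_j$ and with $n_j$ legs. The genus formula gives
$$\sum_j(h_j-1)\ \ge\ g-1-\sum_{v\text{ special}}(g_v-1+n_v)\ \ge\ g-1-3c\ \ge\ g_p-1.$$
Therefore $\sum h_j\ge g_p$ and $\sum\lfloor h_j/2\rfloor\ge m_2$. So we can distribute $C_1,\dots,C_m$ among these graphs, with total genus at most $h_j$ on the $j$-th.

Each of these graphs contributes the class of a point of $\overline M_{h_j,n_j}$. We may replace it by any other point, which changes the numerical class only by a nonzero factor. Choose the stabilization of a pointed rational curve that carries the assigned tails and enough further elliptic tails.

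The new cycle is supported on curves with tails $C_1,\dots,C_m$. Its intersection number with $V$ is nonzero, so it meets $V$. ∎

**6.3.** *Proof of Theorem 1.4.* Let $V$ be the closure of $[X]$ in $\overline M_g$ over $\overline{\mathbb Q}$. It has codimension $c(X)$. By Proposition 6.2, $V_{\tilde k}$ contains a curve with the prescribed tails.

Choose a formal arc through this point that is Zariski dense in $V_{\tilde k}$. After a ramified base change it carries a stable curve $\mathcal X$, to which Theorem 1.6 applies.

The geometric generic fiber of $\mathcal X$ and the curve $X$ are base changes of the same curve over the algebraic closure of $\overline{\mathbb Q}(V)$. Retract rationality is unaffected by extensions of algebraically closed fields. So $\mathcal M(n,L)$ is not retract rational for $X$. ∎

Corollary 1.5 follows, because a very general member $X$ of a subvariety of codimension at most $c$ has $c(X)\le c$.

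**Remark 6.4.**

1. Theorem 1.6 puts no condition on the attaching points or on the other components. It therefore applies to some loci of much larger codimension. For example, tails attached at Weierstrass points give limits of hyperelliptic curves. So the conclusion of Theorem 1.4 holds for the very general hyperelliptic curve of genus $g\ge g_p$.
2. Some restriction on the genus is necessary, since $\mathcal M(2,\mathcal O)\cong\mathbb P^3$ for $g=2$ [NR]. We do not claim that $g_p$ or the factor $3$ is optimal.
3. We do not decide the range $g<g_p$, nor whether any exceptional curve exists in large genus.
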